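# Non-uniqueness for the cubic Schrödinger equation in $L^2(\mathbb T^2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cubic nonlinear Schrödinger equation on the square torus is locally well-posed in $H^s$ for every $s>0$. We prove that it is ill-posed in the critical space $L^2$, for both signs of the nonlinearity. For a dense set of data in $L^2$ there is a continuum of distinct solutions in $C_tL^2_x\cap L^4_{t,x}$, each a strong limit of smooth solutions in that space. Hence the flow has no continuous extension to any open subset of $L^2$, even with values in distributions. The same holds on almost every rectangular torus.

## 1. Introduction

Consider the mass-critical equation
$$iu_t+\Delta u=\pm|u|^2u,\qquad u(0)=u_0,\tag{1.1}$$
on $\mathbb T^2_\theta=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2\pi\theta^{-1}\mathbb Z)$, with normalized measure. The square torus is $\theta=1$.

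**Previous results.** On $\mathbb R^2$ the equation is locally well-posed in $L^2$, with uniqueness in $C_tL^2_x\cap L^4_{t,x}$ (Cazenave–Weissler [3]). Well-posedness in $L^2$ also holds on $\mathbb R\times\mathbb T$ (Takaoka–Tzvetkov [15]).

On the square torus, Bourgain [1] proved local well-posedness in $H^s$ for $s>0$. Bourgain and Demeter [2] supplied the estimates needed for all $\theta$. For $s<0$ the equation is ill-posed, already for functions of one variable [5].

De Silva, Pavlović, Staffilani and Tzirakis [8] proved global well-posedness of the defocusing equation on the square torus for $s>2/3$. Herr and Kwak reached every $s>0$, first for small mass [12] and then for arbitrary mass [13].

The endpoint $s=0$ has remained open since [1]. Kishimoto [14] showed that a flow on $L^2$ cannot be $C^3$, and Herr and Kwak [13] showed that it cannot be locally uniformly continuous. These results exclude a proof by iteration, but leave open both continuity and uniqueness. We show that both fail.

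**The result.** We assume
$$\liminf_{q\to\infty}\ q\operatorname{dist}(q\theta,\mathbb Z)=0,\qquad q\in\mathbb N.\tag{1.2}$$
This holds for every rational $\theta>0$ and for almost every $\theta>0$. Put
$$\mathcal Y=C([0,T];L^2(\mathbb T^2_\theta))\cap L^4([0,T]\times\mathbb T^2_\theta).$$

**Theorem 1.** *Assume (1.2) and take either sign in (1.1). For a dense set of $u_0\in L^2(\mathbb T^2_\theta)$ there is $T>0$ with the following property. For every $t_0\in(0,T]$ there is a continuum of distributional solutions $u\in\mathcal Y$ with $u(0)=u_0$ such that:*

1. *each is the limit in $\mathcal Y$ of smooth solutions of (1.1), and in particular conserves mass;*
2. *their spatial means $t\mapsto\int u(t,x)\,dx$ are pairwise distinct functions on $[0,t_0]$.*

**Corollary 2.** *Assume (1.2). Let $\mathcal U\subset L^2(\mathbb T_\theta^2)$ be open and nonempty, and let $T>0$. No continuous map $\mathcal U\to\mathcal D'((0,T)\times\mathbb T_\theta^2)$ agrees, for all smooth data in $\mathcal U$, with the classical solution on its interval of existence.*

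Thus (1.1) is locally well-posed in $H^s(\mathbb T^2_\theta)$ if and only if $s>0$. The failure at $s=0$ occurs for arbitrarily small data, and inside the class in which uniqueness holds on $\mathbb R^2$. We make no claim about badly approximable $\theta$, or about the quintic equation on the circle.

**The mechanism.** We attach infinitely many high-frequency packets to the zero Fourier mode. The $j$-th packet has size $e^{-2^j}$ in $L^2$. It behaves like a finite-dimensional oscillator near a saddle with instability rate $R^j$, where $R$ is a large constant.

This combination of small mass and fast instability is possible because the number of rectangles in an $N\times N$ lattice box has an extra factor $\log N$. The axis-parallel rectangles couple the box to the zero mode with a strength that does not decay in $N$. When oscillator $j+1$ leaves its saddle, it sends a pulse through the zero mode which dislodges oscillator $j$. The delays are summable, so a perturbation at arbitrarily high frequency has a fixed effect in arbitrarily short time.

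Several ingredients have precedents. The logarithmic limit of the resonant system, and the role of Gaussians in it, come from Faou–Germain–Hani [9]; see also [13]. Realizing a resonant model by dilating its frequencies goes back to Colliander–Keel–Staffilani–Takaoka–Tao [7]. Rational approximation on irrational tori is used in [14, 10]. Non-uniqueness arriving from infinite frequency appears in Christ's generalized solutions below $L^2(\mathbb T)$ [4], and in the work of Coiculescu–Palasek on Navier–Stokes [6].

The proof uses only standard ODE theory and Schauder's fixed point theorem. Sections 2–4 realize one oscillator inside (1.1). Sections 5–8 build the chain.

## 2. Driving the equation by its zero mode

Conjugation turns the focusing equation into $iu_t-\Delta u=|u|^2u$. We therefore treat $iu_t\pm\Delta u=|u|^2u$; this sign will play no role.

Let $\Lambda=\mathbb Z\times\theta\mathbb Z$, and for a path $A(t)\in\ell^1(\Lambda)$ put
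$$\mathsf SA(t,x)=\sum_{\xi\in\Lambda}A_\xi(t)e^{i(\xi\cdot x\mp|\xi|^2t)}.$$
The substitution $u=e^{-2i\|u_0\|_2^2t}\,\mathsf SA$ gives
$$i\dot A_\xi=\sum_{\xi^1-\xi^2+\xi^3=\xi}\big(1-\mathbf 1_{\xi^1=\xi^2}-\mathbf 1_{\xi^3=\xi^2}\big)e^{\pm2it\Omega}A_{\xi^1}\bar A_{\xi^2}A_{\xi^3},\tag{2.1}$$
where $\Omega=(\xi^1-\xi^2)\cdot(\xi^3-\xi^2)$ and superscripts are indices.

This is an ODE in $\ell^1(\Lambda)$. A solution with rapidly decreasing data stays rapidly decreasing, by Gronwall's inequality in weighted $\ell^1$ norms. It conserves the $\ell^2$ norm and gives a smooth solution $u$.

Fix $z_0\in\mathbb C$ and $0<T\le1$. Write $[z]_{\kappa,t}$ for the $\kappa$-Hölder seminorm on $[0,t]$, and set
$$Z_k=\{z\in C([0,T];\mathbb C):z(0)=z_0,\ [z]_{1/2,T}\le k\},\qquad k=1,3.$$
These sets are convex, and compact in the uniform topology.

A *system* consists of a Banach space $\mathcal X$ and maps $\mathcal N(t,\cdot)=(F,G)(t,\cdot)$ from $\mathbb C\oplus\mathcal X$ to itself. We require that $\mathcal N(t,\cdot)$ be the restriction to the diagonal of a real-trilinear map, bounded uniformly in $t$, and that $t\mapsto\mathcal N(t,U)$ be continuous for each $U$.

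For a *prescribed* path $z$, let $w=w[w_0;z]$ solve the *driven equation*
$$i\dot w=G(t,z(t),w),\qquad w(0)=w_0.$$
Its *response* is $F[w_0;z](t)=F(t,z(t),w(t))$. A compact set $\mathcal K\subset\mathcal X$ is *admissible* if $w[w_0;z]$ exists on $[0,T]$ for all $w_0\in\mathcal K$ and $z\in Z_3$.

Equation (2.1) is a system with $z=A_0$ and $\mathcal X=\ell^1(\Lambda\setminus\{0\})$. We call its response $F_{\rm NLS}$. A driven solution solves (2.1) exactly when $i\dot z=F_{\rm NLS}[w_0;z]$.

Two responses $F[z]$ and $\tilde F[z]$ are *$\varepsilon$-close* if $E[z](t)=\int_0^t(\tilde F[z]-F[z])$ satisfies
$$[E[z]]_{3/4,T}\le\varepsilon,\qquad [E[z]-E[z']]_{3/4,t}\le\varepsilon\,[z-z']_{1/2,t}\tag{2.2}$$
for all $z,z'\in Z_1$ and $t\le T$.

**Lemma 3.** *Let $(\mathcal X,\mathcal N)$ and $(\mathcal X_N,\mathcal N_N)$ be systems with a common trilinear bound. Let $\mathcal J_N:\mathcal X\to\mathcal X_N$ be uniformly bounded linear maps, extended by the identity on $\mathbb C$. Suppose that for every fixed $U\in\mathbb C\oplus\mathcal X$,*
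$$\sup_{t\le T}\Big\|\int_0^t\big(\mathcal N_N(s,\mathcal J_NU)-\mathcal J_N\mathcal N(s,U)\big)ds\Big\|\longrightarrow0.\tag{2.3}$$
*Let $\mathcal K$ be admissible and $\varepsilon>0$. Then for large $N$ the set $\mathcal J_N\mathcal K$ is admissible, and for all $w_0\in\mathcal K$:*

- *$\sup_t\|w_N[\mathcal J_Nw_0;z]-\mathcal J_Nw[w_0;z]\|\le\varepsilon$ for all $z\in Z_3$;*
- *the responses $F_N[\mathcal J_Nw_0;\cdot]$ and $F[w_0;\cdot]$ are $\varepsilon$-close.*

*Proof.* By continuous dependence, the trajectories $(z,w[w_0;z])$ with $(w_0,z)\in\mathcal K\times Z_3$ form a compact set of continuous paths. They can therefore be approximated uniformly, to any accuracy, by finitely many step functions. The integrand in (2.3) is Lipschitz in $U$ on bounded sets, uniformly in $N$. Hence (2.3) holds uniformly with $U$ replaced by these trajectories.

Gronwall's inequality and continuation now give admissibility and the first assertion. They also show that the integrated difference $E_N$ of the responses tends to zero uniformly on $\mathcal K\times Z_3\times[0,T]$. Since $\partial_tE_N$ is uniformly bounded, the first bound in (2.2) follows from
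$$[E]_{3/4,T}\le(2\sup|E|)^{1/4}(\sup|\dot E|)^{3/4}.\tag{2.4}$$

For the second bound, let $d=[z-z']_{1/2,t}$. By causality we may assume $0<d\le2$. Put $\zeta(s)=d^{-1}(z-z')(\min(s,t))$. Then $z'+\sigma\zeta\in Z_3$ for $0\le\sigma\le2$. Set
$$e(\sigma,s)=E_N[z'+\sigma\zeta](s).$$
Differentiating the driven equations in $\sigma$ and applying Gronwall's inequality bounds $\partial_\sigma^2e$ and $\partial_s\partial_\sigma e$, independently of $N,w_0,z,z',t$. Since $e\to0$ uniformly, Taylor's formula gives $\partial_\sigma e\to0$ uniformly. By (2.4), $[\partial_\sigma e(\sigma,\cdot)]_{3/4,T}\le\varepsilon$ for large $N$. Integrate over $0\le\sigma\le d$ and use $z'+d\zeta=z$ on $[0,t]$. ∎

For $\lambda>0$, the *oscillator* $\mathcal O_\lambda$ is the system with state $m=(a,b,r)\in\mathbb C^3$ given by
$$\begin{aligned}
i\dot a&=\lambda\big[(7|a|^2+6|b|^2)a+3b^2\bar a\big]+2|a|^2a,\\
i\dot b&=\lambda\big[(7|b|^2+6|a|^2)b+3a^2\bar b\big]+2(|b|^2+2|r|^2)b+2r^2\bar z,\\
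i\dot r&=2|b|^2r+2zb\bar r,\\
F_\lambda&=2r^2\bar b.
\end{aligned}\tag{2.5}$$
The coupling to $z$ does not depend on $\lambda$. The next two sections prove that any such oscillator can be added to the Schrödinger equation.

**Proposition 4.** *Let $\lambda,\varepsilon>0$. Let $\mathcal K$ be admissible for (2.1), and $\mathcal K'$ admissible for $\mathcal O_\lambda$. There is a linear map $\mathcal I$ from $\mathbb C^3$ to the rapidly decreasing sequences on $\Lambda\setminus\{0\}$ such that $\mathcal K+\mathcal I\mathcal K'$ is admissible and, for all $w_0\in\mathcal K$ and $m_0\in\mathcal K'$:*

*(a) $F_{\rm NLS}[w_0+\mathcal Im_0;\cdot]$ is $\varepsilon$-close to $F_{\rm NLS}[w_0;\cdot]+F_\lambda[m_0;\cdot]$;*

*(b) for all $z\in Z_3$, with an absolute constant $C$,*
$$\big\|\mathsf Sw[w_0+\mathcal Im_0;z]-\mathsf Sw[w_0;z]\big\|_{\mathcal Y}\le C(1+\lambda)^{1/4}\sup_t|m[m_0;z]|+\varepsilon.$$

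## 3. The oscillator as a limit of resonant systems

Fix $\lambda>0$. For large $N$ put
$$n=\big\lceil(\log N/(2\pi\lambda))^{1/2}\big\rceil,\qquad I=\{o\}\cup(\{1,\dots,n\}\times\mathbb Z),\qquad o=(0,0).$$
A *label* is a pair $g=(X,Y)\in I^2\subset\mathbb Z^4$, with $X=(h_1,k_1)$ and $Y=(h_2,k_2)$. We call $h=(h_1,h_2)$ its *cell* and $k=(k_1,k_2)$ its *position*. A cell is *interior* if $h_1,h_2\ge1$. The value of a function $U$ at the label $0=(o,o)$ plays the role of $z$.

Let $\mathcal V$ be the set of primitive $v\in\mathbb Z^2$ with $v_1\ne0$ and $v_2>0$, and write $v^\perp=(-v_2,v_1)$. Define
$$\mathcal R(U)=\mathcal A(U)+\mathcal B(U)-\mathbf 1_{g\ne0}|U|^2U,\tag{3.1}$$
where
$$\mathcal A(U)(X,Y)=2\sum_{X'\ne X,\ Y'\ne Y}U(X,Y')\overline{U(X',Y')}U(X',Y).$$
The term $\mathcal B$ vanishes outside the interior cells. Within each interior cell it acts on the position variable by
$$\mathcal B(U)(k)=\sum_{v\in\mathcal V}\ \sum_{l,l'\in\mathbb Z\setminus\{0\}}U(k+lv)\overline{U(k+lv+l'v^\perp)}U(k+l'v^\perp).$$
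Thus $\mathcal A$ sums over all axis-parallel rectangles, and $\mathcal B$ over the tilted rectangles inside a cell.

Put $\varpi(0)=1$ and $\varpi(h)=(nN)^{-1/2}$ for $h\ge1$. Define
$$W(g)=\varpi(h_1)\varpi(h_2)e^{-|k|/N},\qquad\|U\|_W=\sup_g|U(g)|/W(g).$$
Then $\|W\|_{\ell^2}\le C$. In this section $C$ is absolute.

**Lemma 5.** *The trilinear map defining $\mathcal R$ has norm at most $C(1+\lambda)$ for $\|\cdot\|_W$. The part of $\mathcal B$ with $|v|>N$ has norm $O(n^{-2})$.*

*Proof.* The last term of (3.1) is bounded because $W\le1$. For $\mathcal A$, the triangle inequality gives
$$W(X,Y')W(X',Y')W(X',Y)\le W(X,Y)\,\varpi(h_1')^2\varpi(h_2')^2e^{-|k'|/N}.\tag{3.2}$$
The sum of the right side over $(X',Y')$ is at most $CW(X,Y)$.

For $\mathcal B$, write $P=lv$, $Q=l'v^\perp$ and $\tilde k=k+P+Q$. Orthogonality gives
$$|k|^2+|\tilde k|^2=|k+P|^2+|k+Q|^2.\tag{3.3}$$
Let $d=\min(|k+P|,|k+Q|)$. Then (3.3) implies $|k|\le|k+P|+|k+Q|-d/2$. Also $|v|\le d+|\tilde k|$, because $|P|,|Q|\ge|v|$. Hence
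$$|k+P|+|\tilde k|+|k+Q|\ge|k|+\tfrac12|v|+\tfrac12|\tilde k|.$$
For fixed $k$ and $v$, the points $\tilde k$ lie in a translated square lattice of spacing $|v|$. The contribution of $v$ is therefore at most
$$Cn^{-2}\big(N^{-2}+|v|^{-2}\big)e^{-|v|/(2N)}\,W(g).$$
The sum over all $v$ is at most $Cn^{-2}(\log N)W(g)\le C\lambda W(g)$. The sum over $|v|>N$ is at most $Cn^{-2}W(g)$. ∎

Define $\chi_0,\chi_1$ on $\mathbb Z/5\mathbb Z$ by $\chi_0(\pm1)=1$ and $\chi_1(\pm1)=\pm1$, with both zero elsewhere. Let $\Gamma_1(x)=c_NN^{-1/2}e^{-x^2/N^2}$, normalized by $\sum_{x\in\mathbb Z}\chi_0(x)\Gamma_1(x)^2=1$. Then $c_N$ is bounded and $\int_{\mathbb R}\Gamma_1^2\to5/2$.

In $\ell^2(I)$ let $\mathbf o=\mathbf 1_{\{o\}}$. For $i=0,1$ let $\mathbf f_i$ vanish at $o$ and satisfy $\mathbf f_i(h,x)=n^{-1/2}\Gamma_1(x)\chi_i(x)$ for $h\ge1$. These three vectors are real and orthonormal. Define
$$\iota_N(z,a,b,r)=z\,\mathbf o\otimes\mathbf o+a\,\mathbf f_0\otimes\mathbf f_0+b\,\mathbf f_1\otimes\mathbf f_1+r(\mathbf f_1\otimes\mathbf o+\mathbf o\otimes\mathbf f_1).$$
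This map has norm at most $C$ with respect to $\|\cdot\|_W$.

**Lemma 6.** *Let $\mathcal N_\lambda:\mathbb C^4\to\mathbb C^4$ be the cubic map defined by (2.5). For every fixed $(z,m)$,*
$$\|\mathcal R(\iota_N(z,m))-\iota_N\mathcal N_\lambda(z,m)\|_W\longrightarrow0.$$

*Proof.* Put $U=\iota_N(z,m)$. The last term in (3.1) has norm $O((nN)^{-1})$.

*Axis-parallel rectangles.* By (3.2), we may drop the restriction $X'\ne X$ when $X\ne o$, and the restriction $Y'\ne Y$ when $Y\ne o$, at a cost of $O((nN)^{-1})$. The remaining sums are matrix products. By orthonormality,
$$\mathcal A(U)=2\,\iota_N\big(r^2\bar b,\ |a|^2a,\ (|b|^2+2|r|^2)b+r^2\bar z,\ |b|^2r+zb\bar r\big)+o(1).$$
These are the terms of (2.5) that do not contain $\lambda$.

*Tilted rectangles.* In an interior cell, $U=n^{-1}\Gamma\psi$, where
$$\Gamma=\Gamma_1\otimes\Gamma_1,\qquad\psi=a\,\chi_0\otimes\chi_0+b\,\chi_1\otimes\chi_1.$$
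By (3.3), $\Gamma(k+P)\Gamma(\tilde k)\Gamma(k+Q)=\Gamma(k)\Gamma(\tilde k)^2$.

Fix $v$ with $|v|\le N$, and fix the residues of $l,l'$ modulo $5$. Comparison with an integral gives, uniformly in $k$,
$$\sum_{l,l'}\Gamma(\tilde k)^2=\frac1{25|v|^2}\int_{\mathbb R^2}\Gamma^2+O\Big(\frac1{N|v|}\Big).$$
The omitted terms with $ll'=0$ fit into this error, and the errors sum to $O(1)$ over $|v|\le N$. Since $\int\Gamma^2\to25/4$, Lemma 5 gives
$$\mathcal B(U)(k)=\frac{1+o(1)}{4n^3}\,\Gamma(k)\sum_{v\in\mathcal V,\ |v|\le N}\frac{T_v\psi(k)}{|v|^2}+O(n^{-2})W(g),\tag{3.4}$$
where
$$T_v\psi(k)=\sum_{l,l'\in\mathbb F_5}\psi(k+lv)\overline{\psi(k+lv+l'v^\perp)}\psi(k+l'v^\perp).$$

The function $\psi$ is even and is supported on the square $\{\pm1\}^2\subset\mathbb F_5^2$. In a nonzero term, both $lv$ and $l'v^\perp$ are differences of corners of this square. There are three cases, according to the slope of $v$ modulo $5$.

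- For slopes $0$ and $\infty$, $T_v\psi$ is the matrix product $\psi\psi^*\psi$.
- For slopes $\pm1$, we need $l=0$ or $l'=0$, since each corner lies on only one diagonal. Thus $T_v\psi(k)=(|\psi(k)|^2+|\psi(-k)|^2)\psi(k)=2|\psi(k)|^2\psi(k)$.
- For slopes $\pm2$, we need $l=l'=0$. Thus $T_v\psi=|\psi|^2\psi$.

By Möbius inversion, the number of primitive vectors of length at most $x$ in any given nonzero class modulo $5$ is $x^2/(4\pi)+O(x\log x)$. Each case consists of eight classes and is symmetric under $v\mapsto-v$. So in each case the sum of $|v|^{-2}$ in (3.4) is $(2/\pi)\log N+O(1)$. By the choice of $n$,
$$\mathcal B(U)=\lambda n^{-1}\Gamma\,\big(\psi\psi^*\psi+3|\psi|^2\psi\big)+o(1)W.$$

In the basis $\chi_0\otimes\chi_0,\ \chi_1\otimes\chi_1$, the coefficients of $\psi\psi^*\psi$ are $4|a|^2a$ and $4|b|^2b$. Those of $|\psi|^2\psi$ are
$$(|a|^2+2|b|^2)a+b^2\bar a,\qquad(|b|^2+2|a|^2)b+a^2\bar b.$$
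This gives the terms of (2.5) containing $\lambda$. ∎

## 4. Embedding the resonant system

Now $N$ and $n$ are fixed, and $K\to\infty$ is a new integer parameter. By (1.2), choose integers $q_1\ge K^{15}$ and $q_2>0$ with $|q_1^2-\theta^2q_2^2|\le K^{-15}$. On the square torus one can take $q_1=q_2$. For $g\in\mathbb Z^4$ define the linear maps
$$X_K(g)=k_1+h_1K,\qquad Y_K(g)=k_2+h_2K^3,$$
$$\eta_K(g)=X_K(g)\,(K^4,1)+Y_K(g)\,(-1,K^4),\qquad\xi_K(g)=\operatorname{diag}(q_1,\theta q_2)\,\eta_K(g)\in\Lambda.$$
We need two algebraic facts.

**(I)** *If $\xi\in\mathbb R^2$ and $g\in\mathbb Z^4$ are nonzero, then $\xi\cdot\eta_K(g)$ is a nonzero polynomial in $K$.*

Indeed, it equals $K^4(\xi_1X_K+\xi_2Y_K)+(\xi_2X_K-\xi_1Y_K)$. Both brackets have degree at most $3$. If both vanish, then $X_K=Y_K=0$ identically, so $g=0$.

**(II)** *For nonzero $g,g'\in\mathbb Z^4$, the polynomial $\eta_K(g)\cdot\eta_K(g')$ vanishes identically exactly in the following cases: one vector has the form $(X,o)$ and the other $(o,Y)$; or $h=h'=0$ and $k\cdot k'=0$.*

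Indeed, the polynomial is $(K^8+1)(X_KX_K'+Y_KY_K')$. It vanishes exactly when
$$h_ih_i'=0,\qquad h_ik_i'+h_i'k_i=0\quad(i=1,2),\qquad k\cdot k'=0.$$
If some $h_i$ or $h_i'$ is nonzero, one of the products $X_KX_K'$, $Y_KY_K'$ vanishes identically. Then so does the other, which is the first case.

Consider the *sum system* on
$$\mathcal X=\ell^1(\Lambda\setminus\{0\})\oplus\ell^1(I^2\setminus\{0\}).$$
Its two components obey the driven equations of (2.1) and of $\mathcal R$, with the same $z$, and its response is the sum of their responses.

Define $\mathcal J_K:\mathcal X\to\ell^1(\Lambda\setminus\{0\})$ to be the identity on the first summand. On the second, it sends the unit mass at $g$ to the unit mass at $\xi_K(g)$, or to zero if $\xi_K(g)=0$. Its norm is at most one.

**Lemma 7.** *The maps $\mathcal J_K$ satisfy (2.3), from the sum system to (2.1).*

*Proof.* All the maps are uniformly bounded on $\ell^1$, so we may assume $U$ is finitely supported and treat one triple of inputs at a time.

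Write each input as a pair $(\xi^i,g^i)$. It is *old* if $\xi^i\ne0$ and $g^i=0$, *new* if $\xi^i=0$ and $g^i\ne0$, and otherwise it is the zero mode $(0,0)$. Its actual frequency is $\xi^i+\xi_K(g^i)$. By (I), these frequencies are distinct on any fixed finite set of modes once $K$ is large.

Triples with no new input give the same term in both systems. If the middle input equals exactly one outer input, the coefficient in (2.1) is zero. Three equal new inputs give the last term of (3.1). So assume that there is a new input, and that the middle input differs from both others.

Since $\eta_K(g)=O(K^7)$ for fixed $g$, the phase of the triple is
$$\Omega=q_1^2\,\Omega_2+q_1\,\Omega_1+(\xi^1-\xi^2)\cdot(\xi^3-\xi^2)+O(K^{-1}),$$
where
$$\begin{aligned}\Omega_2&=\eta_K(g^1-g^2)\cdot\eta_K(g^3-g^2),\\ \Omega_1&=(\xi^1-\xi^2)\cdot\eta_K(g^3-g^2)+(\xi^3-\xi^2)\cdot\eta_K(g^1-g^2).\end{aligned}$$
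If either polynomial is nonzero, then $|\Omega|\to\infty$, and the time integral of the term tends to zero uniformly.

This always happens when there is also an old input. Up to exchanging inputs 1 and 3, the possibilities are as follows.

| Input 1 | Input 2 | Input 3 | Nonzero polynomial |
|---|---|---|---|
| new | old | not new | $\Omega_1=(\xi^3-\xi^2)\cdot\eta_K(g^1)$ |
| new | old | new | $\Omega_1=-\xi^2\cdot\eta_K(g^1+g^3)$ |
| old | not old | not old | $\Omega_1=\xi^1\cdot\eta_K(g^3-g^2)$ |
| old | new | old | $\Omega_2=\eta_K(g^2)\cdot\eta_K(g^2)$ |

We used (I). In the second row, $g^1+g^3\ne0$ because the cell indices of a new label are nonnegative and not both zero.

If there is no old input, then $\Omega_1=0$. The triple survives exactly when $\Omega_2\equiv0$, and then $\Omega\to0$. By (II), these are precisely the triples summed in $\mathcal A$ and $\mathcal B$. The factor $2$ in $\mathcal A$ counts the two orders of the outer inputs. ∎

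*Proof of Proposition 4.* Let $\varepsilon'>0$ be small in terms of $\varepsilon$ and $\lambda$. By Lemmas 5 and 6, Lemma 3 applies to $\iota_N$. Fix $N$ so that its conclusions hold with $\varepsilon'$. The resulting driven solutions $U(t)$ of $\mathcal R$ on $I^2\setminus\{0\}$ satisfy
$$\sup_t\|U(t)\|_W\le C\sup_t|m[m_0;z]|+\varepsilon'.\tag{4.1}$$
Since $W\in\ell^1$, they are also solutions in $\ell^1$, and they form a compact set of $\ell^1$ paths.

By Lemma 7, we may apply Lemma 3 again, to $\mathcal J_K$ and $\mathcal K\times\iota_N\mathcal K'$. Put $\mathcal I=\mathcal J_K\iota_N$ with $K$ large. Its values decrease rapidly, because there are finitely many cells and $\xi_K$ is linear. We obtain admissibility, assertion (a), and
$$\sup_t\big\|w[w_0+\mathcal Im_0;z]-w[w_0;z]-\mathcal J_KU\big\|_{\ell^1}\le\varepsilon'.$$

This error contributes at most $2\varepsilon'$ in $\mathcal Y$, so it remains to estimate $\mathsf S\mathcal J_KU$. If $\mathcal N$ is the right side of (2.1), then
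$$\int|\mathsf SA|^4dx=2\|A\|_{\ell^2}^4+\langle\mathcal N(t,A),A\rangle.$$
Extend $U$ by zero at the label $0$. As $K\to\infty$, we have $\|\mathcal J_KU(t)\|_{\ell^2}\to\|U(t)\|_{\ell^2}$ and
$$\|\mathsf S\mathcal J_KU\|_{L^4_{t,x}}^4\longrightarrow\int_0^T\big(2\|U\|_{\ell^2}^4+\langle\mathcal R(U),U\rangle\big)dt.$$
For step functions with finitely supported values, this follows from Lemma 7. By approximation, both limits hold uniformly on our compact set of paths.

By Lemma 5 and $\|W\|_{\ell^2}\le C$, the last integral is at most $C(1+\lambda)\sup_t\|U\|_W^4$, and $\|U\|_{\ell^2}\le C\|U\|_W$. Together with (4.1), this proves (b) for large $K$. ∎

## 5. The oscillators

Fix a trigonometric polynomial $f$. Let $z_0$ be its mean and $w_f$ its sequence of remaining Fourier coefficients. Write $F_f[z]=F_{\rm NLS}[w_f;z]$. Choose $T\le1$ so small that $\{w_f\}$ is admissible and $T^{1/2}|F_f[z]|\le1/2$ on $Z_3$. Gronwall's inequality gives
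$$|F_f[z]-F_f[z']|(t)\le C\sup_{[0,t]}|z-z'|.\tag{5.1}$$

### The saddle

Put $\omega=7/\sqrt8$. Given $\mu\in(0,1)$, $\gamma\ge1$ and a phase $\varphi$, take $\lambda=\gamma/(\sqrt8\mu^2)$ in (2.5) and substitute
$$a=\mu e^{-i\omega\gamma t}\alpha,\qquad b=\mu e^{-i\omega\gamma t}\beta,\qquad r=\mu e^{i\varphi}\rho,\qquad y=(\alpha-1,\beta,\rho-1).$$
With $\vartheta=2\varphi+\omega\gamma t$, the oscillator becomes
$$\gamma^{-1}\dot y=V(y)+\frac\mu\gamma V_1(\vartheta,y,z),\qquad F_\lambda=2\mu^3e^{i\vartheta}\rho^2\bar\beta,\tag{5.2}$$
where
$$V=\frac{-i}{\sqrt8}\Big((7|\alpha|^2+6|\beta|^2-7)\alpha+3\beta^2\bar\alpha,\ \ (7|\beta|^2+6|\alpha|^2-7)\beta+3\alpha^2\bar\beta,\ \ 0\Big),$$
$$V_1=-2i\Big(\mu|\alpha|^2\alpha,\ \ \mu(|\beta|^2+2|\rho|^2)\beta+e^{i\vartheta}\rho^2\bar z,\ \ \mu|\beta|^2\rho+e^{-i\vartheta}z\beta\bar\rho\Big).$$

The field $V$ vanishes at $y=0$, conserves $|\alpha|^2+|\beta|^2$, and is equivariant under $\beta\mapsto-\beta$. Its real linearization $L=DV(0)$ is nilpotent on the $\alpha$ and $\rho$ planes. On the $\beta$ plane it is $\beta\mapsto-i(3\bar\beta-\beta)/\sqrt8$, with eigenvalues $\pm1$.

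Let $\mathbf e$ be a unit eigenvector for the eigenvalue $1$. Let $\ell$ be the real functional with $\ell L=\ell$ and $\ell\mathbf e=1$, and put $\Pi y=y-(\ell y)\mathbf e$. For $s\ge0$ we have $\|e^{sL}\Pi\|\le C(1+s)$ and $\|e^{sL}\|\le Ce^s$.

A solution of $y'=Ly+g$ on $[s_-,s_+]$ satisfies
$$\begin{aligned}
\ell y(s)&=e^{s-s_+}\ell y(s_+)-\int_s^{s_+}e^{s-s'}\ell g(s')\,ds',\\
\Pi y(s)&=e^{(s-s_-)L}\Pi y(s_-)+\int_{s_-}^se^{(s-s')L}\Pi g(s')\,ds'.
\end{aligned}\tag{5.3}$$
Hence, for $0<\kappa\le1/2$ and $\|y\|_\kappa=\sup e^{-\kappa s}|y(s)|$,
$$\|y\|_\kappa\le C_\kappa\big(e^{-\kappa s_-}|\Pi y(s_-)|+e^{-\kappa s_+}|\ell y(s_+)|+\|g\|_\kappa\big).\tag{5.4}$$

The eigenvalue $1$ is simple, and all other eigenvalues of $L$ have nonpositive real part. By the unstable manifold theorem (see [11]), the nonzero solutions of $y'=V(y)$ that decay exponentially as $s\to-\infty$ form exactly two orbits. They are asymptotic to positive and negative multiples of $e^s\mathbf e$, and the reflection $\beta\mapsto-\beta$ exchanges them.

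Let $y_*$ be one such solution, with components $\alpha_*,\beta_*$ and $\rho_*=1$. It is bounded on $\mathbb R$. The function
$$\mathcal L(\zeta)=\int_{\mathbb R}e^{-\zeta s}e^{-i\omega s}\beta_*(s)\,ds$$
is holomorphic for $0<\operatorname{Re}\zeta<1$. It is not identically zero, by injectivity of the Fourier transform.

### Parameters

Let $C_0-1$ be the Lipschitz constant of $V$ on $\{|y|\le3\}$. The zeros of $\mathcal L$ are isolated, so we can fix
$$R\ge\max(1000,40C_0)\quad\text{with}\quad\mathcal L\big((1-i\omega)/R\big)\ne0.$$
This condition is unaffected by a time translation of $y_*$.

From now on, constants $C$ may depend on $R$ and $f$. Choose $\delta\in(0,1/4)$ small in terms of these constants, and so small that $|y_*|$ increases strictly until it reaches $2\delta$. Translate $y_*$ so that $|y_*|$ first equals $\delta$ at $s=0$. Since $\ell$ is nonzero on the $\beta$ plane, there is a real $\vartheta_*$ with
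$$\ell\Big(0,\ \frac{e^{i\vartheta_*}}{1-i\omega}\,\mathcal L\Big(\frac{1-i\omega}R\Big),\ 0\Big)\ne0.\tag{5.5}$$

Set
$$\mu_j=e^{-2^j},\qquad\gamma_j=R^j,\qquad\tau_j=20\cdot2^jR^{-j},$$
and choose phases $\varphi_j$ recursively so that
$$2\varphi_j-2\varphi_{j+1}+\omega(\gamma_j-\gamma_{j+1})\tau_{j+1}=\vartheta_*.\tag{5.6}$$
We use only indices $j\ge j_*$, where $j_*$ is as large as required below. In particular $\tau_j\le T/2$ and $\mu_j^{1/2}\le\delta/2$.

*Oscillator $j$* is (5.2) with parameters $(\mu_j,\gamma_j,\varphi_j)$ and datum $y_j(0)=p_j\mathbf e$, where $p_j\in[-1,1]$. Write $\lambda_j$ for its value of $\lambda$, and $F_j$ for its response.

Let $z\in Z_3$. While $|y_j|\le3$, the quantities $|\alpha|^2+|\beta|^2$ and $\rho$ change by $O(\mu_j)$ on $[0,T]$. Initially $|\alpha|^2+|\beta|^2\le2$ and $\rho=1$. Thus $y_j$ exists on $[0,T]$, with
$$|y_j|\le3,\qquad|F_j|\le C\mu_j^3.$$
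For two driving paths and the same $p_j$, Gronwall's inequality gives
$$|y_j[z]-y_j[z']|(t)\le C\mu_je^{C_0\gamma_jt}\sup_{[0,t]}|z-z'|.\tag{5.7}$$

**Lemma 8 (balancing).** *There is a continuous map $z\mapsto p_j[z]$ on $Z_1$ such that, with this datum, $\sup_{[0,T]}|y_j|\le\mu_j^{1/2}$.*

*Proof.* Use the time $s=\gamma_jt\in[0,\gamma_jT]$. Solve (5.3) with $\Pi y(0)=0$, $\ell y(\gamma_jT)=0$ and
$$g=V(y)-Ly+(\mu_j/\gamma_j)V_1.$$
On the ball $\sup|y|\le\mu_j^{1/2}$, this $g$ has size $O(\mu_j)$ and Lipschitz constant $O(\mu_j^{1/2})$. The integral operator in (5.3) has norm $O(\gamma_j^2)$ for the supremum norm. Since $\gamma_j^2\mu_j^{1/2}\to0$, we obtain a contraction of the ball that depends continuously on $z$. Put $p_j[z]=\ell y(0)$. ∎

**Lemma 9 (shape of a pulse).** *Let $z\in Z_1$ and $p_j\in[-1,1]$, and suppose $\sup_{[0,\tau_j]}|y_j|=\delta$. Then*
$$|y_j(\tau_j+s/\gamma_j)|\le Ce^{2s/R}\qquad(-\gamma_j\tau_j\le s\le0).$$
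*Any sequence of such solutions with $j\to\infty$ has a subsequence along which $y_j(\tau_j+s/\gamma_j)$ converges, locally uniformly on $\mathbb R$, to $y_*$ or its reflection.*

*Proof.* Apply (5.4) on $[-\gamma_j\tau_j,0]$ with $\kappa=2/R$. Here $\Pi y$ vanishes at the left endpoint, and $|g|\le C\delta|y|+C\mu_j$. Therefore
$$\|y\|_\kappa\le C\big(\delta+\delta\|y\|_\kappa+\mu_je^{40\cdot2^j/R}\big).$$
The last term in the bracket is at most $1$. For small $\delta$ this proves the bound.

The rescaled solutions have bounded derivatives, and their domains exhaust $\mathbb R$. A subsequential limit solves $y'=V(y)$, decays exponentially at $-\infty$, and satisfies $\sup_{s\le0}|y|=\delta$. By our normalization it is $y_*$ or its reflection. ∎

## 6. Assembling smooth solutions

Let $\mathcal Q=\prod_{j\ge j_*}[-1,1]$, with the product topology. Starting from $\{w_f\}$, apply Proposition 4 successively to the oscillators $j=j_*,j_*+1,\dots$, with tolerances $\varepsilon_j=\mu_j^4$. At step $j$, the set $\mathcal K'$ consists of all data of oscillator $j$ with $|p_j|\le1$.

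After step $J$ we have rapidly decreasing data and driven solutions $w_J[p;z]$ of (2.1). They depend continuously on $(p,z)\in\mathcal Q\times Z_1$ and involve only the coordinates $p_j$ with $j\le J$. Their responses $F^J[p;z]$ satisfy
$$\int_0^tF^J[p;z]=\int_0^t\Big(F_f[z]+\sum_{j=j_*}^JF_j[p_j;z]\Big)+\sum_{j=j_*}^JE_j[p;z](t).\tag{6.1}$$
Here $E_j$ obeys (2.2) with $\varepsilon=\mu_j^4$, and involves only the $p_i$ with $i\le j$.

Put $v_J[p;z]=z+\mathsf Sw_J[p;z]$. By Proposition 4(b),
$$\|v_J[p;z]-v_{J-1}[p;z]\|_{\mathcal Y}\le C(1+\lambda_J)^{1/4}\mu_J\le C\gamma_J^{1/4}\mu_J^{1/2}.\tag{6.2}$$
This is summable. Hence $v_J$ converges uniformly to a continuous map
$$v_\infty:\mathcal Q\times Z_1\to\mathcal Y.$$
The initial value $v_\infty[p;z](0)$ does not depend on $z$. It is as close to $f$ in $L^2$ as we wish if $j_*$ is large.

We now impose the equation for the zero mode. Define
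$$\mathcal T_{J,p}z=z_0-i\int_0^tF^J[p;z].$$
By (6.1), for $z\in Z_1$,
$$[\mathcal T_{J,p}z]_{1/2,T}\le\tfrac12+C\sum_{j\ge j_*}\mu_j^3\le1.$$
Schauder's theorem gives a fixed point $z_{J,p}\in Z_1$. It yields a solution of (2.1) on $[0,T]$, and hence a smooth solution of the Schrödinger equation. By ODE theory in $\ell^1$, the fixed point is unique and depends continuously on $p$.

Apply Schauder's theorem also to $z\mapsto\mathcal T_{J,p[z]}z$, where $p[z]=(p_j[z])_j$ comes from Lemma 8. We obtain $p^J\in\mathcal Q$ such that all the oscillators driven by $z_{J,p^J}$ satisfy
$$\sup_{[0,T]}|y_j|\le\mu_j^{1/2}.\tag{6.3}$$

For $0\le\sigma\le1/2$, obtain $p^{J,\sigma}$ from $p^J$ by adding $\sigma$ to the $J$-th coordinate only. Write $z^{J,\sigma}$ and $y_j^{J,\sigma}$ for the corresponding zero mode and oscillators, and put
$$H_j^J(\sigma)=\sup_{[0,\tau_j]}|y_j^{J,\sigma}|.$$
These functions are continuous in $\sigma$, and
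$$H_j^J(0)\le\delta/2,\qquad H_J^J(1/2)>\delta.\tag{6.4}$$

## 7. Each pulse triggers the next

**Proposition 10.** *There is $j_1\ge j_*$ such that, for all $J>j\ge j_1$ and $\sigma\in[0,1/2]$,*
$$H_{j+1}^J(\sigma)=\delta\quad\Longrightarrow\quad H_j^J(\sigma)\ge\delta.$$

*Proof.* Suppose not. Then there is a sequence of triples $(j,J,\sigma)$ with $j\to\infty$, $H_{j+1}^J(\sigma)=\delta$ and $H_j^J(\sigma)<\delta$. All limits below are along this sequence. In this proof, $\Delta$ denotes the value of a quantity at $\sigma$ minus its value at $0$. We work on $0\le t\le\tau_j$.

*Step 1: the slower oscillators and the errors are negligible.* For $i<j$ we have
$$C_0\gamma_i\tau_j\le C_0\gamma_i\tau_{i+1}=40C_02^i/R\le2^i.$$
Thus (5.1) and (5.7) give
$$|\Delta F_f(t)|+\sum_{i<j}|\Delta F_i(t)|\le C\sup_{[0,t]}|\Delta z|\le Ct^{1/2}h(t),\qquad h(t):=[\Delta z]_{1/2,t}.$$
Among the errors in (6.1), only $E_J$ involves the perturbed parameter. Hence
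$$\Big[\sum_i\Delta E_i\Big]_{3/4,t}\le h(t)+2\mu_J^4.$$

Put $B=\sum_{i=j}^J\Delta F_i$ and $B^*(t)=\sup_{[0,t]}|B|$. The fixed point equation and (6.1) give
$$h\le t^{1/2}B^*+Cth+t^{1/4}(h+2\mu_J^4).$$
Since $\tau_j\to0$, it follows that $h\le2t^{1/2}B^*+\mu_J^4$. Substituting back, and using $J\ge j+1$,
$$\Big|i\Delta z(t)-\int_0^tB\Big|\le C\big(\tau_j^{5/4}B^*(t)+\mu_{j+1}^4\big).\tag{7.1}$$
Note that $\gamma_j\tau_j^{5/4}\to0$, because $R>32$.

*Step 2: the incoming pulse.* Use the time $s=\gamma_j(t-\tau_{j+1})$. It ranges over $[-s_0,s_1]$, where
$$s_0=40\cdot2^j/R,\qquad s_1=20\cdot2^j-s_0\ge19\cdot2^j.$$
Put $\Theta=2\varphi_{j+1}+\omega\gamma_{j+1}\tau_{j+1}$ and
$$\Phi(s)=e^{-i\Theta}\mu_{j+1}^{-3}\sum_{i=j+1}^J\Delta F_i.$$

Oscillator $j+1$ at $\sigma=0$, together with all oscillators $i\ge j+2$, contributes $O(\mu_{j+1}^{1/2})$ to $\Phi$. This follows from (6.3) and $|F_i|\le C\mu_i^3$. Moreover $\mu_{j+1}^{1/2}\le e^{-2s_0}$. Apply Lemma 9 to the perturbed oscillator $j+1$, whose rescaled time is $Rs$. After passing to a subsequence, we get, for a fixed sign,
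$$|\Phi(s)|\le C\min(1,e^{2s}),\qquad\Phi(s)\longrightarrow\pm2e^{i\omega Rs}\,\overline{\beta_*(Rs)}.\tag{7.2}$$

*Step 3: the equation of oscillator $j$.* Set
$$\nu=\mu_j\mu_{j+1}^3\gamma_j^{-2}=e^{-7\cdot2^j}R^{-2j},\qquad d(s)=\nu^{-1}\Delta y_j,$$
$$d^*(s)=\sup_{[-s_0,s]}|d|,\qquad\Psi(s)=\min(e^{2s},e^{s/2}).$$
Since $j<J$, we have $d(-s_0)=0$. By assumption, $\nu|d|\le2\delta$. Also $|\Delta F_j|\le C\mu_j^3\nu|d|$, and $\gamma_j\mu_{j+1}e^{2s_0}\to0$. Therefore (7.1) and (7.2) yield
$$ie^{-i\Theta}\gamma_j\mu_{j+1}^{-3}\,\Delta z=\int_{-s_0}^s\Phi+o(1)\big(d^*(s)+\Psi(s)\big),\tag{7.3}$$
with $o(1)$ uniform in $s$.

Subtract the two copies of (5.2). We have $V(y)-Ly=O(|y|^2)$, and the unperturbed oscillator is $o(1)$ by (6.3). At $y=0$, the part of $V_1$ that depends on $z$ is $(0,-2ie^{i\vartheta}\bar z,0)$. By (5.6), $\vartheta=\Theta+\vartheta_*+\omega s$. Inserting (7.3) gives
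$$d'=Ld+g_0+g_1,\qquad g_0(s)=\Big(0,\ 2e^{i(\vartheta_*+\omega s)}\int_{-s_0}^s\bar\Phi,\ 0\Big),\tag{7.4}$$
where
$$|g_0|\le C\Psi,\qquad|g_1|\le\big(C\nu|d|+o(1)\big)d^*+o(1)\Psi.\tag{7.5}$$
In particular, $|g_0+g_1|\le C\Psi+C\delta d^*$ for large $j$.

*Step 4: a bound for $d$.* On $[-s_0,0]$, Duhamel's formula and $\|e^{sL}\|\le Ce^s$ give
$$\sup e^{-2s}|d|\le C+C\delta\sup e^{-2s}|d|.$$
Thus $|d|\le Ce^{2s}$ there.

On $[0,s_1]$ apply (5.4) with $\kappa=1/2$. The boundary terms are bounded, because $|d(0)|\le C$ and
$$|d(s_1)|\le2\delta/\nu\le e^{s_1/2}$$
for large $j$. We obtain $\|d\|_{1/2}\le C+C\delta\|d\|_{1/2}$. Altogether,
$$d^*(s)\le C\Psi(s)\qquad(-s_0\le s\le s_1).\tag{7.6}$$

*Step 5: contradiction.* Applying $\ell$ to (7.4) and integrating gives
$$e^{-s_1}\ell d(s_1)=\int_{-s_0}^{s_1}e^{-s}\ell(g_0+g_1)\,ds.$$
The left side tends to zero. By (7.5) and (7.6), the integrand is dominated by the integrable function $Ce^{-s}\Psi(s)$. Also $g_1\to0$ pointwise, since $\nu\to0$.

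By (7.2) and dominated convergence, $\ell$ must therefore vanish on the vector in the $\beta$ plane given by
$$e^{i\vartheta_*}\int_{\mathbb R}e^{-(1-i\omega)s}\int_{-\infty}^se^{-i\omega Rs'}\beta_*(Rs')\,ds'\,ds=\frac{e^{i\vartheta_*}}{R(1-i\omega)}\,\mathcal L\Big(\frac{1-i\omega}R\Big).$$
This contradicts (5.5). ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* By compactness, choose a sequence $J\to\infty$ along which $p^J\to p^*$ in $\mathcal Q$ and $z^{J,0}\to z^*$ in $Z_1$. Put
$$u_0=v_\infty[p^*;z^*](0).$$
By (6.2), $\|u_0-f\|_2$ is arbitrarily small when $j_*$ is large. Since $f$ was any trigonometric polynomial, the data obtained in this way are dense in $L^2$.

Let $t_0\in(0,T]$, and fix $j\ge j_1$ with $\tau_j\le t_0$. Let $J>j$. By (6.4) and the intermediate value theorem, $H_J^J$ takes the value $\delta$. If $H_{i+1}^J$ takes the value $\delta$ for some $i\ge j$, then so does $H_i^J$, by Proposition 10, (6.4) and the intermediate value theorem. Descending to $i=j$, we find $\sigma$ with $H_j^J(\sigma)=\delta$.

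For this $\sigma$, oscillator $j$ has the same datum as at $\sigma=0$. Yet the two trajectories differ by at least $\delta/2$ at some time in $[0,\tau_j]$. By (5.7),
$$\sup_{[0,t_0]}|z^{J,\sigma}-z^{J,0}|\ge c_j>0,$$
where **$c_j$ is independent of $J$**.

Fix any $c\in[0,c_j]$. By continuity in $\sigma$, there is $\sigma_J$ with
$$\sup_{[0,t_0]}|z^{J,\sigma_J}-z^{J,0}|=c.$$
Only the $J$-th parameter was changed, so $p^{J,\sigma_J}\to p^*$ in $\mathcal Q$. Along a further subsequence, $z^{J,\sigma_J}\to z_c\in Z_1$, and
$$\sup_{[0,t_0]}|z_c-z^*|=c.\tag{8.1}$$

The uniform convergence of $v_J$ and the continuity of $v_\infty$ give
$$v_J[p^{J,\sigma_J};z^{J,\sigma_J}]\longrightarrow v_\infty[p^*;z_c]\quad\text{in }\mathcal Y.$$
The initial values converge to $u_0$ in $L^2$. Undoing the substitution that led to (2.1), we obtain smooth solutions converging in $\mathcal Y$ to
$$u^c=e^{-2i\|u_0\|_2^2t}\,v_\infty[p^*;z_c].$$

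Convergence in $L^4_{t,x}$ lets us pass to the limit in the cubic term. Thus $u^c$ is a distributional solution with datum $u_0$. Its spatial mean is $e^{-2i\|u_0\|_2^2t}z_c(t)$. By (8.1), these means are pairwise distinct on $[0,t_0]$ as $c$ ranges over $[0,c_j]$. In the focusing case, take complex conjugates. ∎

*Proof of Corollary 2.* Choose $u_0\in\mathcal U$ as in Theorem 1, and take $t_0$ smaller than both time lengths involved. There are two sequences of smooth data converging to $u_0$ in $L^2$ whose classical solutions have different distributional limits on $(0,t_0)\times\mathbb T_\theta^2$. A continuous extension would force these limits to agree. ∎
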